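\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\norm}[1]{\|#1\|}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{\bf Endpoint maximal estimates for a class of dispersive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}\quad We prove that $\sup_{0\le t\le1}|e^{it\phi(\sqrt{-\Delta})}f|$ belongs to $L^2(\R)$ for every $f\in H^{a/4}(\R)$, whenever $\phi$ behaves like $r^a$ at infinity with $a>0$, $a\ne1$. The same holds for radial data in all dimensions, and $a/4$ cannot be lowered. This settles the endpoint left open by Kenig--Ponce--Vega, Sj\"olin and Walther. In particular, for $0<a<1$, Carleson's convergence problem on the line has a positive answer in the critical space $H^{a/4}$.

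{\bf Keywords:}\quad Maximal estimates, dispersive equations, pointwise convergence

{\bf 2020 MS Classification:}\quad 42B25, 42B37, 35Q41

\section{Introduction}

This paper is concerned with the maximal function of the solutions to
\begin{equation}\label{eq}
i\partial_tu=-\phi(\sqrt{-\Delta})u,\qquad u(0)=f,
\end{equation}
where $x\in\R^n$ and $\phi:(0,\infty)\to\R$ is smooth. Writing $U(t)=e^{it\phi(\sqrt{-\Delta})}$, we ask for which $s$ one has
\begin{equation}\label{max}
\Big\|\sup_{0\le t\le1}|U(t)f|\Big\|_{L^2(\R^n)}\lesssim\norm f_{H^s(\R^n)}.
\end{equation}

The model case is $n=1$, $\phi(r)=r^a$. For $a>1$, \eqref{max} holds if $s>a/4$ and fails if $s<a/4$; see Kenig, Ponce and Vega \cite{KPV}, where it is a basic tool for the KdV equation, and Sj\"olin \cite{Sj94}. Walther \cite{Wa95} found the same threshold for $0<a<1$. Radial data and nonhomogeneous symbols were treated in \cite{Sj94,Wa01,DN}, again with strict inequality. For $a=2$, Rogers and Villarroya \cite{RV} gave the sharp conditions for the $L^q(\R)$ version of \eqref{max} for every $q\ne2$. To our knowledge, the case $s=a/4$ of \eqref{max} has remained open for every $a\neq1$.

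The local version of \eqref{max} governs the almost everywhere convergence $U(t)f\to f$. For $n=1$ and $a>1$, convergence holds exactly when $s\ge1/4$ \cite{Ca,DK,Sj87}. For $n\ge2$ and $a=2$, the threshold is $n/(2(n+1))$ \cite{Bo,DGL,DZ}, and convergence at the threshold has recently been announced in \cite{OAI}. For $n=1$ and $0<a<1$, the threshold is $a/4$ \cite{Wa95,DS}, and convergence at the threshold was, as far as we know, also open.

For a single dyadic frequency, \eqref{max} with $s=a/4$ follows from van der Corput's lemma. The difficulty is to sum the frequencies in $\ell^2$, because the kernel bounds add up to $|x-y|^{-1}$. We work in the setting of Guo, Peng and Wang \cite{GPW}. Like them, we separate low from high frequencies, estimate each dyadic piece at its own scale, and reduce radial problems to one dimension by Bessel functions. They reach their endpoint decay rate by observing that different pieces travel at different speeds, so that only boundedly many are stationary at a given point $(x,t)$.

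Our summation for \eqref{max} resembles theirs in this respect. We show that a dyadic piece can be nearly extremal only if the graph of the maximizing time $t(x)$ runs along tubes with the speed of that piece. This is Theorem \ref{t2} below, and it is essential that it has no $\varepsilon$-loss. Tubes with different speeds overlap very little, and this allows us to sum. The proof of Theorem \ref{t2} uses refined decoupling \cite{GIOW} and the Furstenberg set estimate of Orponen and Shmerkin \cite{OS}.

Our hypotheses are the following.

\smallskip
(H1) There is $a>0$, $a\ne1$, such that for all large $r$,
\[
|\phi'(r)|\sim r^{a-1},\qquad|\phi''(r)|\sim r^{a-2},\qquad|\phi^{(m)}(r)|\lesssim_m r^{a-m}\quad(m\ge3).
\]

(H2) $\phi$ is bounded on $(0,1]$.

\begin{remark}\rm
(H1) is the high frequency assumption of \cite{GPW} with $m_1=\alpha_1=a$ in their notation. At low frequency $\phi$ may degenerate in any way.
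\end{remark}

Let $\triangle_0$ be the Fourier projection to $\{|\xi|<2\}$, and let $\triangle_k$, $k\ge1$, be the projection to $\{2^k\le|\xi|<2^{k+1}\}$. For $f\in L^2$, each $U(t)\triangle_kf(x)$ is continuous in $(x,t)$. The main result reads as follows.

\begin{theorem}\label{t1}
Assume (H1) and (H2). Let $n=1$, or let $n\ge2$ and consider only radial data.\\
(a) Estimate \eqref{max} holds with $s=a/4$. More strongly,
\begin{equation}\label{main}
\Big\|\sup_{0\le t\le1}\sum_{k\ge0}|U(t)\triangle_kf|\Big\|_2\lesssim\norm f_{H^{a/4}}.
\end{equation}
(b) If $f\in H^{a/4}$, then for almost every $x$ the series $U(t)f(x)=\sum_kU(t)\triangle_kf(x)$ converges uniformly in $t\in[0,1]$, and $U(t)f(x)\to f(x)$ as $t\to0$.\\
(c) Estimate \eqref{max} fails for every $s<a/4$.
\end{theorem}

\begin{remark}\rm
Part (c) comes from the usual wave packet example and is included for completeness. We make no claim for nonradial data in dimensions $n\ge2$.
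\end{remark}

We write $A\lesssim B$ for $A\le CB$, and $A\sim B$ if in addition $B\lesssim A$. The constants $C$ (large) and $c$ (small) may change from line to line. We put $\langle z\rangle=1+|z|$ and $\norm\cdot_p=\norm\cdot_{L^p}$. If $Q$ is an interval or a square, $3Q$ is its concentric triple.

Section 2 contains the weighted estimate for one frequency. In Section 3 we sum the frequencies and prove Theorem \ref{t1}. Concrete equations are discussed in Section 4.

\section{Weighted Estimate}

In this section $h:\R\to\R$ is smooth and
\begin{equation}\label{h}
|h'(0)|\lesssim1,\qquad|h''|\sim1,\qquad|h^{(m)}|\lesssim_m1\quad(m\ge3).
\end{equation}
For $g\in L^2$ supported in $[-1,5]$ we set
\[
Eg(x,t)=\int e^{i(x\xi+th(\xi))}g(\xi)\,d\xi .
\]
A positive Borel measure $\mu$ on $\R^2$ is called \emph{admissible} if $\mu(B(z,r))\lesssim r$ for all $z\in\R^2$ and $r\ge1$. The constants below depend on $h$ and $\mu$ only through the constants in these conditions.

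\begin{theorem}\label{t2}
There is $\kappa\in(0,1/2)$ with the following property. Let $R\ge1$, $\sigma>0$, and let $\mu$ be an admissible measure supported in $\R\times[0,R]$ such that
\begin{equation}\label{thin}
\mu\{(x,t):|x+th'(\xi)-v|\le R^{1/2}\}\le\sigma R\qquad\text{for all }\xi\in[1,2],\ v\in\R.
\end{equation}
Then, for $g$ supported in $[1,2]$,
\[
\int|Eg|^2d\mu\lesssim\sigma^\kappa R^{1/2}\norm g_2^2 .
\]
\end{theorem}

Without the factor $\sigma^\kappa$, this bound goes back to Mattila \cite{Ma}. We first recall its proof from the decay estimate, together with a bilinear consequence.

\begin{lemma}\label{l1}
Let $\mu$ be admissible and $0<r\le1$.\\
{\rm(i)} If $F\in L^2(\R^2)$ and $\widehat F$ is supported in a translate of $\{(\xi,\omega):|\xi|\le C,\ |\omega-h(\xi)|\le Cr\}$, then $\int|F|^2d\mu\lesssim r^{1/2}\norm F_2^2$.\\
{\rm(ii)} If $\mu$ is supported in $\R\times[0,R]$, $R\ge1$, then $\int|Eg|^2d\mu\lesssim R^{1/2}\norm g_2^2$.\\
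{\rm(iii)} If the supports of $g_1,g_2$ are at distance at least $1/2$, and $g_1$ is supported in an interval of length $O(r)$, then
\[
\int|Eg_1Eg_2|^2d\mu\lesssim r^{1/2}\norm{g_1}_2^2\norm{g_2}_2^2 .
\]
\end{lemma}

\begin{proof}
(i) A modulation of $F$ removes the translation. Take a real $\psi\in C_c^\infty$ equal to $1$ on $[-C,C]$. The multiplier $\psi(\xi)\psi((\omega-h(\xi))/r)$ leaves $F$ unchanged. Regard it as an operator $T:L^2(\R^2)\to L^2(\mu)$. Then $TT^*$ has kernel $K(z-z')$, where
\[
K(x,t)=r\,\eta(rt)\int e^{i(x\xi+th(\xi))}\psi(\xi)^2d\xi
\]
and $\eta$ is a Schwartz function. The integral is $O(\langle t\rangle^{-1/2})$ by van der Corput's lemma. It is $O(\langle x\rangle^{-3})$ for $|x|\gg|t|$ by integration by parts. Hence $|K(z)|\lesssim r\langle z\rangle^{-1/2}\langle rz\rangle^{-2}$. Summing over dyadic annuli gives $\int|K(z-z')|d\mu(z')\lesssim r^{1/2}$, and Schur's test proves (i).

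(ii) Apply (i) with $r=1/R$ to $\chi(t/R)Eg$, where $\widehat\chi\in C_c^\infty$ and $|\chi|\ge1$ on $[0,1]$.

(iii) The map $(\xi_1,\xi_2)\mapsto(\xi_1+\xi_2,h(\xi_1)+h(\xi_2))$ is at most two-to-one, and its Jacobian is $|h'(\xi_1)-h'(\xi_2)|\gtrsim1$ on the supports. By Plancherel's theorem, $\norm{Eg_1Eg_2}_2\lesssim\norm{g_1}_2\norm{g_2}_2$. The spectrum of the product lies within $O(r)$ of a translate of the graph of $h$, so (i) applies.
\end{proof}

We next introduce wave packets. Let $\delta=R^{-1/2}$ be a small dyadic number, and let $\theta$ run over the dyadic intervals of length $\delta$, with centres $\xi_\theta$. Let $\psi_\theta$ be a rescaled copy of a fixed bump function, equal to $1$ on $\theta$ and supported in $3\theta$. Expanding $g1_\theta$ in a Fourier series on $3\theta$, we obtain
\[
g=\sum_Tg_T,\qquad g_T=\alpha_T\psi_\theta(\xi)e^{-iv\xi},\qquad T=(\theta,v),\quad v\in\frac{2\pi}{3\delta}\Z .
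\]
We call $m_T=\delta|\alpha_T|^2$ the \emph{mass} of $T$, and the line $x+th'(\xi_\theta)=v$ its \emph{axis}. By Parseval's identity, for every set $\W$ of packets,
\begin{equation}\label{orth}
\sum_Tm_T\sim\norm g_2^2,\qquad\Big\|\sum_{T\in\W}g_T\Big\|_2^2\lesssim\sum_{T\in\W}m_T .
\end{equation}
Integration by parts gives, for $|t|\lesssim R$ and all $N$,
\begin{equation}\label{tail}
|Eg_T(x,t)|\lesssim_N(\delta m_T)^{1/2}\langle\delta(x+th'(\xi_\theta)-v)\rangle^{-N}.
\end{equation}

We shall use two known results. The first is the refined decoupling theorem \cite[Theorem 4.2]{GIOW} in the plane with $p=6$, written for the packets above (see also \cite{CIW} for this form).

\begin{lemma}[Guth--Iosevich--Ou--Wang]\label{l2}
Let $\nu>0$ and $M\ge1$. Let $\W$ be a set of packets with comparable masses and $|v|\lesssim R$. Let $Y\subset[-2R,2R]^2$ be a union of lattice squares of side $R^{1/2}$, each within distance $R^{(1+\nu)/2}$ of at most $M$ of the axes. Then
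\[
\Big\|\sum_{T\in\W}Eg_T\Big\|_{L^6(Y)}\lesssim_\nu R^\nu\Big(\frac M{\#\W}\Big)^{1/3}\Big(\sum_{T\in\W}m_T\Big)^{1/2}.
\]
\end{lemma}

For the second, let $|P|_\delta$ denote the $\delta$-covering number of $P$. A nonempty bounded set $P$ is a \emph{$(\delta,s,A)$-set} if $|P\cap B(z,r)|_\delta\le Ar^s|P|_\delta$ for all $z$ and all $r\ge\delta$.

\begin{lemma}[Orponen--Shmerkin]\label{l3}
There is $\varepsilon_0\in(0,1)$ such that the following holds for all small $\delta$. Let $P\subset[0,1]^2$ be a $(\delta,1,\delta^{-\varepsilon_0})$-set, and let $\cL$ be a family of lines $x+wt=v$ with $|w|\le C$. Suppose that for each $p\in P$ there is a subfamily of lines passing within distance $\delta$ of $p$, whose slopes $w$ form a $(\delta,\frac12,\delta^{-\varepsilon_0})$-set. Then $\#\cL\ge\delta^{-1-\varepsilon_0}$.
\end{lemma}

This is \cite[Theorem 1.3]{OS} with $(s,t)=(\frac12,1)$. It is stated there for dyadic tubes. To obtain the form above, normalize the slopes by a fixed dilation, replace each line by the $O(1)$ neighbouring dyadic tubes, and decrease $\varepsilon_0$.

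These two results improve Lemma \ref{l1}(ii) by a power of $R$ for transversal waves. The idea of combining refined decoupling with Furstenberg estimates is due to Wang and Wu \cite{WW}, and Wu \cite{Wu} used it to gain an explicit power for the broad part of $Eg$ on one-dimensional sets. The next proposition is a qualitative bilinear variant of that estimate. We prove it directly from Lemmas \ref{l1}--\ref{l3}.

\begin{proposition}\label{p1}
There is $\kappa\in(0,1/2)$ such that
\[
\int|Eg_1Eg_2|\,d\mu\lesssim R^{1/2-\kappa}\norm{g_1}_2\norm{g_2}_2
\]
whenever $R\ge1$, $\mu$ is admissible and supported in $\R\times[0,R]$, and $g_1,g_2$ have supports in $[0,4]$ at distance at least $1$.
\end{proposition}

\begin{proof}
By Lemma \ref{l1}(ii) we may assume that $R$ is large. Enlarging $R$ by a bounded factor, we make $\delta=R^{-1/2}$ dyadic. Put $\varepsilon=\varepsilon_0/10$ and let $0<\nu\ll\varepsilon$. We write $A\lessapprox B$ for $A\lesssim_\nu R^{C\nu}B$ with an absolute constant $C$.

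\textbf{Step 1.} We localize. Let $D_l=[lR,(l+1)R)\times[0,R]$, $l\in\Z$, and put $\beta_{i,l}^2=\sum_Tm_T\langle v/R-l\rangle^{-2}$, the sum being over the packets of $g_i$. Then $\sum_l\beta_{i,l}^2\lesssim\norm{g_i}_2^2$. By \eqref{tail}, the packets with $|v-lR|>CR$ contribute $O(R^{-10}\beta_{i,l})$ to $Eg_i$ on $D_l$. The remaining $O(R)$ packets have total mass $O(\beta_{i,l}^2)$.

By Cauchy--Schwarz in $l$ and translation, we may therefore assume that $\mu$ is carried by $D_0$, so that its total mass is $O(R)$, and that $g_i$ is the sum of a family $\T_i$ of $O(R)$ packets of total mass at most $1$. Packets with $m_T\le R^{-10}$ are negligible. At the cost of a factor $(\log R)^2$, we may also assume $m_T\sim\bar m_i$ for all $T\in\T_i$. It suffices to prove
\begin{equation}\label{goal}
\int|Eg_1Eg_2|\,d\mu\lessapprox\delta^{\varepsilon/3}R^{1/2},
\end{equation}
since we can then take $\kappa=\varepsilon/10$ and $\nu$ small enough.

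Partition $D_0$ into squares $Q$ of side $R^{1/2}$. Let $\T_i(Q)$ consist of those $T\in\T_i$ whose axis passes within $R^{1/2+\nu}$ of the centre of $Q$. Let $g_{i,Q}$ be their sum and $m_i(Q)$ their total mass. By \eqref{tail}, $Eg_i=Eg_{i,Q}+O(R^{-10})$ on $Q$, and we ignore such errors. An axis from $\T_1$ and an axis from $\T_2$ are transversal, so they are both close to only $O(R^{2\nu})$ squares. Therefore
\begin{equation}\label{kak}
\sum_Qm_1(Q)m_2(Q)\lessapprox1 .
\end{equation}
Set $b(Q)=(\mu(Q)m_1(Q)m_2(Q))^{1/2}$. Lemma \ref{l1}(iii) with $r=1$, \eqref{orth}, \eqref{kak} and Cauchy--Schwarz give, for any family $\cP$ of squares,
\begin{equation}\label{bQ}
\int_Q|Eg_{1,Q}Eg_{2,Q}|\,d\mu\lesssim b(Q),\qquad\sum_{Q\in\cP}b(Q)\lessapprox\Big(\sum_{Q\in\cP}\mu(Q)\Big)^{1/2}.
\end{equation}

\textbf{Step 2.} We sort the squares into three cases.

\textbf{Case 1.} $\mu(Q)\le\delta^\varepsilon R^{1/2}$. Here we follow the bilinear refined Strichartz argument of \cite{DGL}. Discard the squares for which some $\T_i(Q)$ is empty. Split the others into $O(\log^2R)$ classes, on each of which $\#\T_i(Q)\sim M_i$ for $i=1,2$. Let $Y$ be the union of the $N$ squares of one class, and let $Y^*$ be the union of their triples. Since $\bar m_i\#\T_i\lesssim1$, Lemma \ref{l2} gives $\norm{Eg_i}_{L^6(Y^*)}\lessapprox(M_i\bar m_i)^{1/3}$. By \eqref{kak}, $NM_1\bar m_1M_2\bar m_2\lessapprox1$. Hence $F=Eg_1Eg_2$ satisfies $\norm F_{L^3(Y^*)}\lessapprox N^{-1/3}$.

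The function $F$ is $O(1)$ and has spectrum in a fixed ball, so $|F|^3\lesssim|F|^3*|\eta|$ with a fixed Schwartz function $\eta$. Admissibility gives $\int_Y|F|^3d\mu\lesssim\norm F_{L^3(Y^*)}^3+R^{-10}$. By H\"older's inequality,
\[
\int_Y|F|\,d\mu\lessapprox\mu(Y)^{1/3}\Big(\frac{\mu(Y)}N\Big)^{1/3}\lesssim R^{1/3}(\delta^\varepsilon R^{1/2})^{1/3}=\delta^{\varepsilon/3}R^{1/2}.
\]

\textbf{Case 2.} $\mu(Q)>\delta^\varepsilon R^{1/2}$ and $m_1(Q),m_2(Q)\le\delta^{1/2+\varepsilon}$. Then $b(Q)\le\delta^{\varepsilon/2}R^{-1/2}\mu(Q)$, so these squares contribute $O(\delta^{\varepsilon/2}R^{1/2})$.

\textbf{Case 3.} $\mu(Q)>\delta^\varepsilon R^{1/2}$ and, by symmetry, $m_1(Q)>\delta^{1/2+\varepsilon}$. For a dyadic interval $\tau$ of length $r\in[\delta,1]$, let $g_{1,Q,\tau}$ and $m_1(Q,\tau)$ be the sum and the total mass of the packets in $\T_1(Q)$ with $\theta\subset\tau$. Call $\tau$ \emph{heavy} if
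\[
m_1(Q,\tau)>\delta^{-\varepsilon}r^{1/2}m_1(Q).
\]
There are at most $\delta^\varepsilon r^{-1/2}$ heavy intervals of length $r$. By Lemma \ref{l1}(iii),
\[
\int_Q|Eg_{1,Q,\tau}Eg_{2,Q}|\,d\mu\lesssim r^{1/4}\big(\mu(Q)m_1(Q,\tau)m_2(Q)\big)^{1/2}.
\]
By Cauchy--Schwarz, the sum over the heavy intervals of length $r$ is $O(\delta^{\varepsilon/2}b(Q))$.

Let $\G(Q)$ be the set of packets in $\T_1(Q)$ whose interval $\theta$ lies in no heavy interval. Grouping the other packets according to the maximal heavy interval containing $\theta$, we see that they contribute $\lessapprox\delta^{\varepsilon/2}b(Q)$. If $\G(Q)$ has total mass at most $\delta^\varepsilon m_1(Q)$, then it contributes $O(\delta^{\varepsilon/2}b(Q))$ as well, and \eqref{bQ} gives an acceptable sum over such squares.

There remains the family $\cP$ of squares in Case 3 for which
\begin{equation}\label{good}
\sum_{T\in\G(Q)}m_T>\delta^\varepsilon m_1(Q).
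\end{equation}
By \eqref{bQ}, the estimate \eqref{goal} will follow once we show
\begin{equation}\label{few}
\sum_{Q\in\cP}\mu(Q)\le\delta^\varepsilon R .
\end{equation}

\textbf{Step 3.} Suppose that \eqref{few} fails. Since $\mu(Q)\lesssim R^{1/2}$, we have $\#\cP\gtrsim\delta^{-1+\varepsilon}$. Since $\mu(Q)>\delta^\varepsilon R^{1/2}$, a ball of radius $rR$ with $r\ge\delta$ meets $O(r\delta^{-1-\varepsilon})$ squares of $\cP$. Thus their centres, divided by $R$, form a $(\delta,1,C\delta^{-2\varepsilon})$-set.

Let $X_T$, $T\in\T_1$, be independent random variables, uniformly distributed on $[0,1]$. For $Q\in\cP$ and $T\in\G(Q)$ put $p_{T,Q}=\delta^{-1/2+\varepsilon}m_T/m_1(Q)$. Since $\theta$ is not heavy, $p_{T,Q}\le1$. Define
\[
\cL=\{T\in\T_1:X_T\le\delta^{-1}m_T\},\qquad\cL(Q)=\{T\in\G(Q):X_T\le p_{T,Q}\}.
\]
We have $\cL(Q)\subset\cL$ because $m_1(Q)>\delta^{1/2+\varepsilon}$. By Markov's inequality, $\#\cL\le2\delta^{-1}$ with probability at least $1/2$.

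By \eqref{good}, the expectation of $\#\cL(Q)$ is at least $\delta^{-1/2+2\varepsilon}$. For a dyadic interval $\tau$ of length $r\in[\delta,1]$, the expected number of $T\in\cL(Q)$ with $\theta\subset\tau$ is at most $(r/\delta)^{1/2}$; it is zero if $\tau$ is heavy. By Chernoff's inequality, each of the events
\[
\#\cL(Q)\ge\tfrac12\delta^{-1/2+2\varepsilon},\qquad\#\{T\in\cL(Q):\theta\subset\tau\}\le\delta^{-\varepsilon}(r/\delta)^{1/2}
\]
fails with probability at most $\exp(-c\delta^{-\varepsilon})$. There are $O(\delta^{-3})$ such events. We can therefore fix an outcome for which all of them hold and $\#\cL\le2\delta^{-1}$.

Taking $r=\delta$, we see that each $\cL(Q)$ involves at least $\frac12\delta^{-1/2+3\varepsilon}$ distinct intervals $\theta$. As $h'$ is bi-Lipschitz, the slopes of its axes form a $(\delta,\frac12,C\delta^{-4\varepsilon})$-set. After division by $R$, these axes pass within $\delta_1=\delta^{1-2\nu}$ of the centre of $Q$. In $\R$ or $\R^2$, a $(\delta,s,A)$-set is a $(\delta_1,s,CA\delta^{-4\nu})$-set. So Lemma \ref{l3} applies at scale $\delta_1$ and yields
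\[
2\delta^{-1}\ge\#\cL\ge\delta^{-(1-2\nu)(1+\varepsilon_0)}.
\]
This is false for small $\nu$ and large $R$, which proves \eqref{few}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t2}}]
By Lemma \ref{l1}(ii) we may assume $\sigma\le1$. Let $r_0$ be the least dyadic number not smaller than $\min(1,(\sigma R)^{-1/2})$. For a dyadic interval $\tau\subset[1,2]$ write $g_\tau=g1_\tau$. We use a Whitney decomposition as in \cite{TVV}, stopped at length $r_0$:
\begin{equation}\label{whit}
|Eg|^2\lesssim\sum_{|\tau|=r_0}|Eg_\tau|^2+\sum_{r_0\le r\le1/4}\ \sum_{\tau\asymp\tau',\,|\tau|=r}|Eg_\tau Eg_{\tau'}|.
\end{equation}
Here $\tau\asymp\tau'$ means that $\tau,\tau'$ have the same length, are not adjacent, and have adjacent parents.

Consider the first sum. If $g'$ is supported within $R^{-1/2}$ of $\xi_0\in[1,2]$, insert a smooth cutoff at that scale. For $|t|\le R$, the corresponding $TT^*$ kernel is bounded by $CR^{-1/2}\langle R^{-1/2}(x+th'(\xi_0))\rangle^{-2}$. By \eqref{thin} and Schur's test,
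\[
\int|Eg'|^2d\mu\lesssim\sigma R^{1/2}\norm{g'}_2^2 .
\]
Each $\tau$ of length $r_0$ splits into $O(\sigma^{-1/2})$ such intervals. By Cauchy--Schwarz, the first sum in \eqref{whit} contributes $O(\sigma^{1/2}R^{1/2}\norm g_2^2)$.

Now let $\tau\asymp\tau'$ have length $r$. Both lie in an interval $[\xi_0,\xi_0+4r]\subset[1,2]$. Put
\[
\tilde h(\xi)=\frac{h(\xi_0+r\xi)-h(\xi_0)-r\xi h'(\xi_0)}{r^2},\qquad\Lambda(x,t)=\big(r(x+th'(\xi_0)),\,r^2t\big).
\]
Then $\tilde h$ satisfies \eqref{h} uniformly. With $\tilde E$ its extension operator and $\tilde g_\tau(\xi)=g_\tau(\xi_0+r\xi)$, we have $|Eg_\tau|=r|\tilde E\tilde g_\tau|\circ\Lambda$. The preimage under $\Lambda$ of a ball of radius $\rho\geq1$ lies in a ball of radius $C\rho r^{-2}$. Hence $r^2\Lambda_*\mu$ is admissible, and it is supported in $\R\times[0,Rr^2]$. Proposition \ref{p1} gives
\[
\int|Eg_\tau Eg_{\tau'}|\,d\mu\lesssim(Rr^2)^{1/2-\kappa}\norm{\tilde g_\tau}_2\norm{\tilde g_{\tau'}}_2=R^{1/2}(Rr^2)^{-\kappa}\norm{g_\tau}_2\norm{g_{\tau'}}_2 .
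\]
Each $\tau$ has $O(1)$ partners, and $Rr^2\ge\sigma^{-1}$ in every term of the second sum in \eqref{whit}. Summing the geometric series in $r$, we bound its contribution by $C\sigma^\kappa R^{1/2}\norm g_2^2$.
\end{proof}

\section{Maximal Estimate}

In this section we derive Theorem \ref{t1} from Theorem \ref{t2}. Fix $k_0\ge1$ so that the bounds in (H1) hold for $r\ge2^{k_0-1}$. Fix also a measurable function $t(\cdot):\R\to[0,1]$; no constant will depend on it. For $k\ge k_0$ put
\[
R_k=2^{ak},\qquad L_k=2^{(a-1)k},\qquad\sigma_k=R_k^{-1/4}.
\]
Thus $L_k$ is comparable to the speed of waves of frequency $2^k$.

\begin{definition}
A $k$-tube is a set
\[
T=\{(x,t):0\le t\le1,\ |x+t\phi'(\xi)-v|\le L_kR_k^{-1/2}\}
\]
with $\xi\in[2^k,2^{k+1}]$ and $v\in\R$. The $k$-density of a bounded measurable set $\Omega\subset\R$ is
\[
d_k(\Omega)=L_k^{-1}\sup_T|\{x\in\Omega:(x,t(x))\in T\}|,
\]
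where the supremum is over all $k$-tubes.
\end{definition}

A $k$-tube projects onto an $x$-interval of length $O(L_k)$, so $d_k(\Omega)\lesssim1$. Let $\gamma=\kappa/8$.

\begin{lemma}\label{l4}
Let $n=1$, $k\ge k_0$, and let $\widehat{f_k}$ be supported in $[2^k,2^{k+1}]$. Then $u_k(x)=|U(t(x))f_k(x)|$ satisfies
\[
\norm{u_k}_{L^2(\Omega)}\lesssim d_k(\Omega)^{4\gamma}\,2^{ak/4}\norm{f_k}_2 .
\]
\end{lemma}

\begin{proof}
Let $h(\xi)=R_k^{-1}\phi(2^k\xi)$ on $[1,2]$. Using a cutoff supported in $[1/2,4]$ to join $h''$ to the constant $h''(1)$, we extend $h$ to $\R$ so that \eqref{h} holds uniformly in $k$. Put $g(\xi)=2^{k/2}\widehat{f_k}(2^k\xi)$. Let $\mu$ be the image of Lebesgue measure on $2^k\Omega$ under $y\mapsto(y,R_kt(2^{-k}y))$. Then $\mu(B(z,r))\le2r$, and \eqref{thin} holds with $R=R_k$ and any $\sigma\ge d_k(\Omega)$. Since $\norm{u_k}_{L^2(\Omega)}^2\sim\int|Eg|^2d\mu$, the claim follows from Theorem \ref{t2}.
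\end{proof}

The next lemma expresses the separation of speeds. The selection of tubes by density is in the spirit of Fefferman \cite{Fe}.

\begin{lemma}\label{l5}
There is an integer $C_0$ such that, for every $k\ge k_0$, every bounded measurable set $\Omega$ has a measurable subset $\Omega_k$ with
\[
d_k(\Omega\setminus\Omega_k)\le\sigma_k,\qquad d_j(\Omega_k)\lesssim\sigma_k\quad\text{for all }j\ge k+C_0 .
\]
\end{lemma}

\begin{proof}
As long as the remaining part of $\Omega$ has $k$-density greater than $\sigma_k$, select a $k$-tube $T'$ which shows this, and remove the points $x$ with $(x,t(x))\in T'$. Each step removes measure more than $\sigma_kL_k$, so the process stops. Let $\Omega_k$ be the set of removed points. The first inequality holds by construction.

The sets removed at different steps are disjoint, and each lies in the projection of its tube. Hence at most $C\sigma_k^{-1}(1+\ell/L_k)$ selected tubes have a projection meeting a given interval of length $\ell$.

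Let $T$ be a $j$-tube and $T'$ a $k$-tube. On $T\cap T'$ we have
\[
\Big|t+\frac{x-v}w\Big|\lesssim R_j^{-1/2},\qquad\Big|t+\frac{x-v'}{w'}\Big|\lesssim R_k^{-1/2},
\]
where $|w|\sim L_j$ and $|w'|\sim L_k$. Since $a\ne1$, we can choose $C_0$ so that $|1/w-1/w'|\sim1/\min(L_j,L_k)$ for $j\ge k+C_0$. Eliminating $t$, we find that $T\cap T'$ projects into an interval of length $O(R_k^{-1/2}\min(L_j,L_k))$. Summing over the selected tubes gives
\[
d_j(\Omega_k)\lesssim L_j^{-1}\sigma_k^{-1}\Big(1+\frac{L_j}{L_k}\Big)R_k^{-1/2}\min(L_j,L_k)\lesssim\sigma_k^{-1}R_k^{-1/2}=\sigma_k .\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{t1}}]
The finitely many pieces with $k<k_0$ are harmless in every dimension. Indeed,
\[
\sup_{0\le t\le1}|U(t)\triangle_kf|\le|\triangle_kf|+\int_0^1|U(t)\phi(\sqrt{-\Delta})\triangle_kf|\,dt,
\]
and by (H2) the right side has $L^2$ norm $O(\norm f_2)$. So in (a) we may assume that $\widehat f$ is supported in $|\xi|\ge2^{k_0}$.

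\textbf{Step 1.} We prove (a) for $n=1$. By reflection it is enough to treat positive frequencies. Put
\[
u_k(x)=|U(t(x))\triangle_kf(x)|,\qquad c_k=2^{ak/4}\norm{\triangle_kf}_2 .
\]
Fix $N$. We consider nonempty sets $J\subset\{k_0,\dots,N\}$ whose elements differ by at least $C_0$, and write $d_J=\max_{j\in J}d_j$. Let $B$ be the least constant such that
\begin{equation}\label{B}
\Big\|\sum_{j\in J}u_j\Big\|_{L^2(\Omega)}\le B\,d_J(\Omega)^\gamma\Big(\sum_{j\in J}c_j^2\Big)^{1/2}
\end{equation}
for all such $J$ and $f$ and all bounded measurable $\Omega$. By Lemma \ref{l4}, $B\lesssim N^{1/2}$, so $B$ is finite. We claim that $B\lesssim1$.

Normalize $\sum_{j\in J}c_j^2=1$. Let $d=d_J(\Omega)$, and let $G$ be the left side of \eqref{B}. Put $V_k=\sum_{j\in J,\,j>k}u_j$. Expanding the square and splitting $\Omega$ by Lemma \ref{l5}, we get
\[
G^2\le\sum_{k\in J}\norm{u_k}_{L^2(\Omega)}^2+2\sum_{k\in J}\Big(\norm{u_k}_{L^2(\Omega\setminus\Omega_k)}\,G+\norm{u_k}_{L^2(\Omega)}\norm{V_k}_{L^2(\Omega_k)}\Big).
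\]
Lemma \ref{l4} and the first inequality of Lemma \ref{l5} give
\[
\norm{u_k}_{L^2(\Omega)}\lesssim d^{4\gamma}c_k,\qquad\norm{u_k}_{L^2(\Omega\setminus\Omega_k)}\lesssim\min(d,\sigma_k)^{4\gamma}\le d^{2\gamma}\sigma_k^{2\gamma}.
\]
Applying \eqref{B} to $\{j\in J:j>k\}$ and $\Omega_k$, and using the second inequality of Lemma \ref{l5}, we have
\[
\norm{V_k}_{L^2(\Omega_k)}\lesssim B\sigma_k^\gamma .
\]
Now $c_k\le1$, $d\lesssim1$, $G\lesssim B$ and $\sum_k\sigma_k^\gamma<\infty$. Therefore $G^2\lesssim d^{2\gamma}(1+B)$. By the minimality of $B$ this means $B^2\lesssim1+B$, and the claim follows.

Split $\{k_0,\dots,N\}$ into its residue classes modulo $C_0$, and let $\Omega$ increase to $\R$. We obtain
\[
\Big\|\sum_{k=k_0}^Nu_k\Big\|_2\lesssim\norm f_{H^{a/4}}
\]
uniformly in $N$ and $t(\cdot)$. The finite sum $\sum_{k\le N}|U(t)\triangle_kf(x)|$ is continuous in $(x,t)$, so we can choose a measurable $t(x)$ at which it is at least half its supremum over $t$. Letting $N\to\infty$ proves \eqref{main}.

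\textbf{Step 2.} We prove (a) for radial $f$ and $n\ge2$, using the Bessel function as in \cite{GPW}. Write $\widehat f(\xi)=\rho^{-(n-1)/2}g(\rho)$, where $\rho=|\xi|$. With $r=|x|$,
\[
r^{\frac{n-1}2}U(t)f(x)=C_n\int_0^\infty e^{it\phi(\rho)}(r\rho)^{1/2}J_{\frac{n-2}2}(r\rho)g(\rho)\,d\rho .
\]
For some $b\ne0$ and all $y>0$, one has $y^{1/2}J_{(n-2)/2}(y)=be^{iy}+\bar be^{-iy}+O(\langle y\rangle^{-1})$; see \cite{St}. Hence
\begin{equation}\label{rad}
C_n^{-1}r^{\frac{n-1}2}U(t)f(x)=b\,w(r,t)+\bar b\,w(-r,t)+O(Hg(r)),
\end{equation}
where
\[
w(y,t)=\int_0^\infty e^{i(y\rho+t\phi(\rho))}g(\rho)\,d\rho,\qquad Hg(r)=\int_0^\infty\frac{|g(\rho)|}{1+r\rho}\,d\rho .
\]
The substitution $y=r\rho$ and Minkowski's inequality give
\[
\norm{Hg}_{L^2(0,\infty)}\le\norm g_2\int_0^\infty\frac{dy}{y^{1/2}(1+y)}\lesssim\norm f_2 .
\]
Apply \eqref{rad} to each $\triangle_kf$ and add the absolute values. The errors add up to $O(Hg(r))$. The main terms are bounded by Step 1, since $\norm{\langle\rho\rangle^{a/4}g}_2\sim\norm f_{H^{a/4}}$. This completes the proof of (a).

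\textbf{Step 3.} We prove (b) and (c). The functions $\sup_t\sum_{k>N}|U(t)\triangle_kf|$ decrease with $N$, and by (a) they tend to zero in $L^2$. So they tend to zero almost everywhere. For almost every $x$ the series therefore converges uniformly to a continuous function of $t$, whose value at $t=0$ is $f(x)$. This is (b).

For (c), let $\lambda$ be large and let $g$ be the indicator function of $[\lambda,\lambda+c\lambda^{1-a/2}]$. If $t\in[1/2,1]$ and $y=-t\phi'(\lambda)$, the phase in $w(y,t)$ varies by $O(c^2)$, so $|w(y,t)|\gtrsim\lambda^{1-a/2}$. These points $y$ fill an interval of length $\sim\lambda^{a-1}$. The maximal function thus has $L^2$ norm $\gtrsim\lambda^{1/2}\sim\lambda^{a/4}\norm g_2$, which proves (c) for $n=1$. At the same points, the first derivative test gives $|w(-y,t)|\lesssim\lambda^{1-a}\ll\lambda^{1-a/2}$. Since $\norm{Hg}_2\lesssim\norm g_2$, \eqref{rad} gives the same lower bound for radial data.
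\end{proof}

\section{Application}

We now specialize Theorem \ref{t1} to several equations. Write $|D|=\sqrt{-\Delta}$.

\medskip
1 (Schr\"odinger and Airy equations). For homogeneous symbols the estimate takes a scale invariant form.

\begin{proposition}
Let $a>0$, $a\ne1$, and $T>0$. Then
\[
\Big\|\sup_{|t|\le T}|e^{it|D|^a}f|\Big\|_{L^2(\R)}\lesssim\norm f_2+T^{1/4}\norm{|D|^{a/4}f}_2 .
\]
The same estimate with $a=3$ holds for the Airy group $e^{-t\partial_x^3}$.
\end{proposition}

\begin{proof}
For $T=1$, apply Theorem \ref{t1} with $\phi(r)=\pm r^a$. The general case follows on replacing $f$ by $f(T^{1/a}\cdot)$. The Airy group agrees with $e^{it|D|^3}$ on positive frequencies and with $e^{-it|D|^3}$ on negative ones.
\end{proof}

In particular, the Schr\"odinger maximal operator over $0\le t\le1$ maps $H^{1/2}(\R)$ to $L^2(\R)$, which is the case missing from \cite{RV}. Likewise, the Airy maximal estimate of \cite{KPV} holds in $H^{3/4}(\R)$.

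\medskip
2 (Concave symbols and water waves). For $0<a<1$, convergence fails in $H^s(\R)$ when $s<a/4$, even along suitable sequences of times; see \cite{DS}. Together with Theorem \ref{t1}(b), this completes the solution of Carleson's problem for these symbols on the line.

\begin{corollary}
Let $0<a<1$. Then $e^{it|D|^a}f\to f$ almost everywhere as $t\to0$ for every $f\in H^s(\R)$ if and only if $s\ge a/4$.
\end{corollary}

Linear gravity water waves correspond to $\phi(r)=r^{1/2}$ in infinite depth and to $\phi(r)=(r\tanh r)^{1/2}$ in finite depth. Both satisfy (H1) and (H2) with $a=1/2$. So the maximal estimate and almost everywhere convergence hold in $H^{1/8}(\R)$, and for radial data in $H^{1/8}(\R^2)$.

\medskip
3 (Beam and fourth order Schr\"odinger equations). The symbols $\pm\sqrt{1+r^4}$ satisfy our hypotheses with $a=2$, and $r^2+r^4$ satisfies them with $a=4$.

\begin{corollary}
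Let $n=1$, or let the data be radial. The solution of $\partial_t^2u+\Delta^2u+u=0$ with $(u,\partial_tu)(0)=(u_0,u_1)$ satisfies
\[
\Big\|\sup_{0\le t\le1}|u(t)|\Big\|_2\lesssim\norm{u_0}_{H^{1/2}}+\norm{u_1}_{H^{-3/2}}.
\]
Moreover, $\big\|\sup_{0\le t\le1}|e^{it(\Delta^2-\Delta)}f|\big\|_2\lesssim\norm f_{H^1}$.
\end{corollary}

\begin{proof}
With $\omega=\sqrt{I+\Delta^2}$ we have $u=\frac12\sum_\pm e^{\pm it\omega}(u_0\mp i\omega^{-1}u_1)$. Both estimates now follow from Theorem \ref{t1}(a).
\end{proof}

\end{document}
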